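\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\L{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\X{\mathcal{X}}
\def\bA{\mathbf{A}}
\def\bB{\mathbf{B}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}

\title[Dimension-free concentration]{A formula for dimension-free concentration through Lipschitz and non-Lipschitz observables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The dimension-free concentration function of an arbitrary Polish probability space is determined, up to universal constants, by its spectral gap and the growth of small sets. We obtain a necessary and sufficient condition of the same kind for Talagrand's transportation inequality, and for every convex cost which is quadratic near the origin. For any reversible Markov process, a parallel formula involving exit times gives the dimension-free concentration of observables satisfying a Lyapunov condition. In particular, their Gaussian-exponential concentration is equivalent to reverse hypercontractivity at a single time.
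\end{abstract}

\maketitle

\section{Introduction}

Many applications of concentration of measure rest on estimates which do not deteriorate with the number of variables. Let $(\X,d,\mu)$ be a metric probability space and let $\mu^n$ be the product measure on $\X^n$. Suppose that a class of observables is given on each $\X^n$. Its \emph{dimension-free deviation} at level $p$ is the smallest $r\in[0,\infty]$ such that
\begin{equation}\label{eq:dev}
\mu^n(f>m+r)\le e^{-p}
\end{equation}
for every $n$, every observable $f$ on $\X^n$ and every median $m$ of $f$. We denote it by $D(p)$ when the observables are the $1$-Lipschitz functions for the distance $(\sum_i d(x_i,y_i)^2)^{1/2}$. The problem addressed here is to compute such deviations from a single copy of the space.

Two regimes have been identified with functional inequalities. Gozlan \cite{g09} proved that the Gaussian behaviour $D(p)=O(\sqrt p)$ is equivalent to the transportation inequality $T_2$ of Talagrand \cite{tal}. The behaviour $D(p)=O(p)$ follows from the Poincar\'e inequality \cite{bl}, and Gozlan, Roberto and Samson \cite{grs15} showed that any dimension-free concentration forces this inequality. The Poincar\'e and log-Sobolev inequalities can be tested on pairs of sets, by means of capacities \cite{mazya,br}. The inequality $T_2$ lies strictly between them \cite{ov,bgl,cg}. There are sufficient conditions for it \cite{cg,cgw} and an equivalent functional inequality \cite{grs11}. To our knowledge, however, a geometric characterization was available only on the real line, where Gozlan \cite{g12} obtained one from the monotone rearrangement.

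Less is known beyond Lipschitz observables. For multilinear forms in independent variables, two-sided estimates are now available, see \cite{meller,bmm}. For general functions, Guillin and Joulin \cite{gj} considered a reversible Markov process with generator $\L$ and carr\'e du champ $\Gamma$, and introduced the Lyapunov condition
\begin{equation}\label{eq:gj}
\Gamma(f,f)\le -a\,\frac{\L V}{V}+b .
\end{equation}
Under the entropic inequality they bounded the deviation of such observables by a multiple of $\sqrt{bp}+\sqrt a\,p$, which they called Gaussian-exponential concentration. This bound is dimension-free, because the entropic inequality tensorizes. Their work leaves open which processes have this property, and what the deviation is for the other ones.

We answer both questions with the same objects. For $k\ge1$, call two Borel sets $(A,B)$ a \emph{$k$-pair} if
$$
\mu(A)>0\qquad\text{and}\qquad \mu(B)\le\min\{e^k\mu(A),1/2\}.
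$$
Let $R(k)$ be the supremum of $d(A,B^c)$ over all $k$-pairs. Thus $R(k)$ is the radius by which a set must be enlarged to multiply its measure by $e^k$, or to bring it above $1/2$. With $\lambda_1$ the spectral gap, we prove that, up to universal constants,
$$
D(p)\asymp\sqrt{\frac p{\lambda_1}}+\sup_{1\le k\le p}\sqrt{\frac pk}\,R(k),
\qquad
C_2(\mu)\asymp\frac1{\lambda_1}+\sup_{k\ge1}\frac{R(k)^2}{k},
$$
where $C_2(\mu)$ is the best constant in $T_2$. No curvature, doubling or geodesic assumption is made. The first formula says that there are only two ways of producing a deviation: many coordinates move slightly, as in the central limit theorem, or about $p/k$ coordinates move by $R(k)$ each.

For observables satisfying a Lyapunov condition, the analogous formula holds with $d(A,B^c)$ replaced by the cost, for the process started in $A$, of leaving $B$ quickly. It follows that dimension-free Gaussian-exponential concentration is equivalent to reverse hypercontractivity at one time, a property strictly weaker than the entropic inequality. For diffusions our Lyapunov condition is \eqref{eq:gj}. For jump processes it is an exponential version of \eqref{eq:gj}, which covers the observables of \cite{gj} whose jumps are bounded by $\sqrt a$.

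As an illustration, take a birth-death process on $\N$ with the geometric invariant law of ratio $1/3$ and death rates $r_x$. Dimension-free Gaussian-exponential concentration holds if and only if
\begin{equation}\label{eq:bd}
\sup_{x\ge0,\ k\ge1}\ \frac1k\sum_{i=x+1}^{x+k}\log\Big(1+\frac k{r_i}\Big)<\infty .
\end{equation}
For constant rates it fails, and the term $\sqrt a\,p$ must be replaced by $\sqrt a\,p\log(2+b/a)$.

Section~\ref{sect:prelim} fixes the setting. Section~\ref{sect:main} contains the main results: theorems~\ref{theo:transport} and \ref{theo:lip} on metric spaces, then theorems~\ref{theo:lyap} and \ref{theo:converse} on Markov processes. In section~\ref{sect:ex} we prove a stability theorem for $T_2$, show that $T_2$ can be destroyed by a linear tilt, and treat birth-death processes.

\section{Preliminaries}\label{sect:prelim}

\subsection{Functional inequalities}
The space $(\X,d)$ is complete and separable and $\mu$ is a Borel probability measure. We write $\mu(f)=\int f\,d\mu$ and $\osc f=\sup f-\inf f$. The symbols $\lesssim$ and $\asymp$ hide universal constants only, and both sides may be infinite. For a probability density $h$, put $\Ent_\mu(h)=\mu(h\log h)$. We often use the entropy inequality
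\begin{equation}\label{eq:gibbs}
\mu(hg)\le\Ent_\mu(h)+\log\mu(e^g),
\end{equation}
which is an equality when $h$ is proportional to $e^g$.

In the metric setting, $\lambda_1$ is the largest constant such that
$$
\lambda_1\Var_\mu(f)\le\mu(|\nabla f|^2),\qquad |\nabla f|(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{d(x,y)},
$$
for all bounded Lipschitz $f$. The slope is zero at isolated points. A \emph{cost} is a convex function $\theta:[0,\infty)\to[0,\infty)$ with $\theta(t)=t^2$ on $[0,1]$. Let $L_\theta(\mu)$ be the infimum of the $L>0$ such that, for every probability density $h$,
\begin{equation}\label{eq:T}
\inf_\pi\int\theta\big(d(x,y)/L\big)\,\pi(dx,dy)\le\Ent_\mu(h),
\end{equation}
where $\pi$ runs over the couplings of $h\mu$ and $\mu$. For $\theta(t)=t^2$ this is $T_2$, and we write $C_2(\mu)=L_\theta(\mu)^2$.

In the dynamical setting, $(X_t)_{t\ge0}$ is a conservative c\`adl\`ag Markov process on $\X$ with Borel transition semigroup $(P_t)$, reversible with respect to $\mu$. Unless a starting point is indicated, $X_0$ has law $\mu$. The Dirichlet form is
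\begin{equation}\label{eq:form}
\cE_\mu(f,g)=\lim_{t\to0}\frac1{2t}\,\E\big[(f(X_t)-f(X_0))(g(X_t)-g(X_0))\big],
\end{equation}
and $\lambda_1$ is now the largest constant such that $\lambda_1\Var_\mu(f)\le\cE_\mu(f,f)$. The entropic inequality is $\rho\Ent_\mu(h)\le\cE_\mu(h,\log h)$. On $\X^n$ we run $n$ independent copies of the process and keep the same notation.

To avoid measurability questions, define the exit time of a Borel set by $\tau_B:=\inf\{t\in\Q_+:X_t\notin B\}$. The dynamical counterpart of $R(k)$ is
$$
R_\beta(k):=\sup_{k\text{-pairs }(A,B)}\ -\log\E\big[e^{-\beta\tau_B}\,\big|\,X_0\in A\big],\qquad\beta>0 .
$$

A positive Borel function $W$ belongs to the extended domain if there is a Borel function $\L W$ with the following two properties. Almost surely, $(1+1/W)|\L W|$ is locally integrable along the path. Moreover $W(X_t)-W(X_0)-\int_0^t\L W(X_s)\,ds$ has a modification which is a c\`adl\`ag local martingale. Integration by parts then shows that $W(X_t)\exp(-\int_0^t(\L W/W)(X_s)\,ds)$ is, up to modification, a non-negative local martingale. Hence
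\begin{equation}\label{eq:super}
\E\Big[\frac{W(X_t)}{W(X_0)}\exp\Big(-\int_0^t\frac{\L W}{W}(X_s)\,ds\Big)\,\Big|\,X_0\Big]\le1 .
\end{equation}

\begin{defi}\label{def:lyap}
Let $a,b>0$. A function $f$ on $\X^n$ belongs to $\L^n(a,b)$ if there is $V>0$ such that $W_\pm:=Ve^{\pm f/\sqrt a}$ belong to the extended domain and
\begin{equation}\label{eq:lyap}
\frac a2\Big(\frac{\L W_+}{W_+}+\frac{\L W_-}{W_-}\Big)\le b\qquad\mu^n\text{-a.e.}
\end{equation}
The dimension-free deviation \eqref{eq:dev} of these classes is denoted by $D(p;a,b)$.
\end{defi}

The test function $V$ need not be a product. The class is stable under $f\mapsto-f$, and $D(p;a,b)=\sqrt a\,D(p;1,b/a)$.

\subsection{Diffusion processes}
When the chain rule holds, one has
$$
\frac{\L W_\pm}{W_\pm}=\frac{\L V}V+\frac{\Gamma(f,f)}a\pm\frac{\L f+2\Gamma(\log V,f)}{\sqrt a}.
$$
The last terms cancel in \eqref{eq:lyap}, which is therefore exactly \eqref{eq:gj}.

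\subsection{Markov jump processes}
Let $Q_x(dy)$ be the jump kernel, and write $\Delta=f(y)-f(x)$, so that $\Gamma(f,f)(x)=\frac12\int\Delta^2\,Q_x(dy)$. Condition \eqref{eq:lyap} becomes
$$
a\int\Big(\cosh\frac{\Delta}{\sqrt a}-1\Big)\frac{V(y)}{V(x)}\,Q_x(dy)\le-a\,\frac{\L V}{V}(x)+b .
$$
If $f$ satisfies \eqref{eq:gj} and $|\Delta|\le\sqrt a$ along jumps, then $f\in\L^n(4a,2b)$ with test function $\sqrt V$. To see this, scale to $a=1$, put $z^2=V(y)/V(x)$ and integrate
$$
z\cosh(\Delta/2)-1\le\frac{z^2-1}2+\frac{\sinh^2(\Delta/2)}2\le\frac{z^2-1}2+\frac{\Delta^2}4 .
$$

\section{Main results}\label{sect:main}

We begin with three lemmas common to the two settings. Note that $R(k)$ and $R_\beta(k)$ are non-decreasing in $k$ and $\beta$.

\begin{lemme}\label{lem:sub}
The functions $R$ and $R_\beta$ are subadditive on $[1,\infty)$, and $R_{s\beta}\le sR_\beta$ for $s\ge1$.
\end{lemme}

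\begin{proof}
The last claim is Jensen's inequality. Let $(A,B)$ be a $(k+k')$-pair, let $r>R(k')$, and set $B_1=\{d(\cdot,B^c)\ge r\}$. Then $(B_1,B)$ is not a $k'$-pair, so $\mu(B_1)\le e^{-k'}\mu(B)$. Hence $(A,B_1)$ is a $k$-pair and $d(A,B^c)\le R(k)+r$.

For $R_\beta$, take $r>R_\beta(k')$ and $B_1=\{x:\E_xe^{-\beta\tau_B}<e^{-r}\}$. For the same reason $(A,B_1)$ is a $k$-pair. Given a finite set $F\subset\Q_+$, apply the Markov property at the first time in $F$ at which the process is outside $B_1$. Letting $F$ increase to $\Q_+$ gives
$$
\E[e^{-\beta\tau_B}\mid X_0\in A]\ge e^{-r}\,\E[e^{-\beta\tau_{B_1}}\mid X_0\in A]\ge e^{-r-R_\beta(k)}.\qedhere
$$
\end{proof}

The next lemma shows how a pair of sets, however small, becomes visible in a large product.

\begin{lemme}\label{lem:sets}
Let $1\le k\le p/10$, let $(A,B)$ be a $k$-pair and put $N=\lfloor p/(10k)\rfloor$. For some $n$, the subsets of $\X^n$
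$$
\bA=\big\{\#\{i:x_i\in A\}\ge2N\big\},\qquad \bB=\big\{\#\{i:x_i\in B\}\le N\big\}
$$
satisfy $\mu^n(\bA)\ge2e^{-p}$ and $\mu^n(\bB)\ge1/2$.
\end{lemme}

\begin{proof}
Put $u=\min\{e^k\mu(A),1/2\}$, $l=\lfloor1/(2u)\rfloor\ge1/(4u)$ and $n=2Nl$. The number of coordinates in $B$ is dominated by a binomial variable with integer mean $N$, and $N$ is a median of such a variable. Next split the coordinates into $2N$ groups of size $l$. Each group has a coordinate in $A$ with probability at least $1-e^{-l\mu(A)}\ge e^{-k}/8$. Thus $\mu^n(\bA)\ge e^{-7kN}\ge2e^{-p}$.
\end{proof}

The third lemma is Maurey's tensorization argument \cite{maurey}, restricted to functions of bounded oscillation. Here $U$ is either $Ug(x)=\sup_y\{g(y)-c\,d(x,y)^2\}$, acting on bounded continuous functions, or $Ug=\log P_te^g$, acting on bounded Borel functions. The corresponding operator on $\X^n$ is denoted by $U_n$.

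\begin{lemme}\label{lem:tensor}
Let $K>0$ and $0<\omega\le\infty$. Assume that
\begin{equation}\label{eq:tau}
K\log\mu(e^{g/K})\le\mu(Ug)\qquad\text{whenever }\osc g\le\omega .
\end{equation}
Then the same holds for $(\mu^n,U_n)$. If moreover $\omega=4Kp$, and $g:\X^n\to[0,\omega]$ satisfies $\mu^n(g=0)\ge1/2$ and $\mu^n(U_ng-g)\le Kp$, then $\mu^n(g=\omega)\le e^{-p}$.
\end{lemme}

\begin{proof}
Given $g$ on $\X^n\times\X$, set $G(x)=K\log\int e^{g(x,y)/K}\mu(dy)$. Then $\osc G\le\omega$, and $G(x)\le\int U[g(x,\cdot)](y)\,\mu(dy)$ by \eqref{eq:tau}. The operator $U_n$ is monotone and satisfies Jensen's inequality, so $U_nG(x)\le\int U_{n+1}g(x,y)\,\mu(dy)$. The first claim follows by induction. For the second, $\mu^n(g)\le2Kp$, and therefore $4Kp+K\log\mu^n(g=\omega)\le3Kp$.
\end{proof}

We now come to the key estimate in the metric setting. The idea of treating a bounded part by the Poincar\'e inequality and the tails separately goes back to Cattiaux and Guillin \cite{cg}. Here we cut the test function at quantiles determined by the entropy, and remove both tails using only $R$.

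\begin{lemme}\label{lem:keymetric}
Let $\theta$ be a cost, $L>0$ and $0<\omega\le\infty$. Assume that $\lambda_1L^2\ge16$ and that $\theta(R(2j)/L)<j$ for all integers $1\le j\le\omega$. Put $S_Lg(x)=\sup_y\{g(y)-\theta(d(x,y)/L)\}$. Then for every probability density $h$ and every bounded Borel $g$ with $\osc g\le\omega$,
$$
\mu(hg)\le\mu(S_{3L}g)+1000\,\Ent_\mu(h).
$$
\end{lemme}

\begin{proof}
Write $S=S_L$, $H=\Ent_\mu(h)$ and $g_i=S^ig$. By the triangle inequality, $g\le g_1\le g_2\le g_3\le S_{3L}g$. We may assume $0<H<\infty$. Put $\varepsilon=\min\{128H,1/2\}$ and choose $m_-\le m_+$ such that
$$
\mu(g_1>m_+)\le\varepsilon\le\mu(g_1\ge m_+),\qquad \mu(g_1<m_-)\le\varepsilon\le\mu(g_1\le m_-).
$$
If $\varepsilon=1/2$, take both equal to one median of $g_1$. Set $\bar g=(g_1\wedge m_+)\vee m_-$.

\emph{Step 1: the tails.} Let $A=\{g>m_++j\}$ and $B=\{g_1>m_+\}$, where $1\le j\le\omega$. For $y\in A$ and $x\notin B$ we have $\theta(d(x,y)/L)>j$. Hence $(A,B)$ is not a $2j$-pair, and $\mu(A)\le e^{-2j}\varepsilon$. This bound is also true for $j=0$, and for $j>\omega$, where $A$ is empty. Summing over $j$ gives $\mu(e^{(g-m_+)_+})\le1+5\varepsilon$. Since $g\le\bar g+(g-m_+)_+$, inequality \eqref{eq:gibbs} yields
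\begin{equation}\label{eq:top}
\mu(hg)\le\mu(h\bar g)+H+5\varepsilon .
\end{equation}
The same argument with $A=\{g_3<m_--j\}$ and $B=\{g_2<m_-\}$ gives $\mu((m_--g_3)_+)\le2\varepsilon$. As $S\bar g\le g_2\vee m_-$, we get
\begin{equation}\label{eq:bottom}
\mu(S\bar g)\le\mu(g_3)+2\varepsilon .
\end{equation}

\emph{Step 2: one layer.} Let $0\le\varphi\le1$. Only points within distance $L$ matter in the supremum, so $S\varphi(x)=\sup_y\{\varphi(y)-d(x,y)^2/L^2\}$. Set
$$
\psi(x)=\sup_y\{\varphi(y)-2d(x,y)^2/L^2\},\qquad G=S\varphi-\psi .
$$
Both functions are bounded and Lipschitz. If $y$ realizes $\psi(z)$ up to an error $\eta$, then $d(z,y)^2\le L^2(G(z)+\eta)$. Using $y$ as a competitor for $\psi(z')$ and letting $\eta\to0$, we find
$$
\psi(z)-\psi(z')\le2L^{-2}d(z,z')\big(2L\sqrt{G(z)}+d(z,z')\big).
$$
By continuity of $G$ it follows that $|\nabla\psi|^2\le16G/L^2$. The Poincar\'e inequality gives $\Var_\mu(\psi)\le\mu(G)$. Since $0\le\psi-\varphi\le1$,
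$$
\Var_\mu(\varphi)\le2\mu(G)+2\mu(\psi-\varphi)=2\mu(S\varphi-\varphi).
$$
Now apply \eqref{eq:gibbs} to $(\varphi-\mu(\varphi))/4$, and use $e^u\le1+u+u^2$ on $[-1,1]$. This gives $\mu(h\varphi)-\mu(\varphi)\le4H+\Var_\mu(\varphi)/4$. Altogether,
\begin{equation}\label{eq:layer}
\mu(h\varphi)-\mu(S\varphi)\le4H-\tfrac14\Var_\mu(\varphi).
\end{equation}

\emph{Step 3: adding the layers.} We claim that
\begin{equation}\label{eq:middle}
\mu(h\bar g)\le\mu(S\bar g)+4H .
\end{equation}
If $m_+-m_-\le1$, this follows from \eqref{eq:layer}. Otherwise $\varepsilon=128H$. Cut $[m_-,m_+]$ into intervals of equal length $w\in[1/2,1]$ and write
$$
\bar g=m_-+\sum_i\varphi_i,\qquad\varphi_i=(\bar g-m_--(i-1)w)_+\wedge w .
$$
Each $\varphi_i$ takes both values $0$ and $w$ with probability at least $\varepsilon$. Thus $\Var_\mu(\varphi_i)\ge\varepsilon w^2/2\ge16H$, and \eqref{eq:layer} gives $\mu(h\varphi_i)\le\mu(S\varphi_i)$.

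It remains to check that $m_-+\sum_iS\varphi_i\le S\bar g$. Fix $x$ and let $i$ be the largest index with $S\varphi_i(x)>\varphi_i(x)$; if there is none, there is nothing to prove. Take any $y$ with $\varphi_i(y)-\theta(d(x,y)/L)>\varphi_i(x)$. For $l<i$ we have $\varphi_l(y)=w\ge S\varphi_l(x)$. For $l>i$ we have $\varphi_l(y)\ge\varphi_l(x)=S\varphi_l(x)$. Hence
$$
S\bar g(x)\ge m_-+\sum_{l\ne i}S\varphi_l(x)+\varphi_i(y)-\theta(d(x,y)/L),
$$
and we take the supremum over $y$. This proves \eqref{eq:middle}.

Adding \eqref{eq:top}, \eqref{eq:bottom} and \eqref{eq:middle}, the total error is $5H+7\varepsilon\le1000H$.
\end{proof}

Our first main result characterizes transportation inequalities on every Polish space.

\begin{theo}\label{theo:transport}
For every $(\X,d,\mu)$ and every cost $\theta$,
$$
L_\theta(\mu)\asymp\frac1{\sqrt{\lambda_1}}+\sup_{k\ge1}\frac{R(k)}{\theta^{-1}(k)} .
$$
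In particular, $\mu$ satisfies $T_2$ if and only if $\lambda_1>0$ and $R(k)=O(\sqrt k)$.
\end{theo}

\begin{proof}
Let $L$ be larger than four times the right-hand side. Since $\theta^{-1}$ is concave, $R(2j)<L\theta^{-1}(j)$ for all $j$, so lemma~\ref{lem:keymetric} applies with $\omega=\infty$. By Kantorovich duality, the optimal cost for $\theta(d/(3L))$ is at most $1000\Ent_\mu(h)$. Convexity of $\theta$ gives $L_\theta(\mu)\le3000L$.

Conversely, assume \eqref{eq:T}. The Poincar\'e inequality follows from the usual linearization \cite{ov,bgl}. Indeed, for bounded Lipschitz $f$ we have $\log\mu(e^{sf})\le\mu(S_L(sf))$. As $s\to0$, the functions $s^{-2}(S_L(sf)-sf)$ stay bounded and their upper limit is at most $L^2|\nabla f|^2/4$. Hence $\lambda_1\ge2/L^2$.

Finally let $(A,B)$ be a $k$-pair with $d(A,B^c)>0$, so that $A\subset B$. Put
$$
u=\min\{e^k\mu(A),1/2\},\qquad h=1-2u+2u\,1_A/\mu(A).
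$$
Then $2u\le\mu(h1_A)\le3u$ and $\Ent_\mu(h)\le3u\log(1+2e^k)\le7uk$. Since $\mu(B)\le u$, every coupling moves a mass at least $u$ from $A$ to $B^c$. Therefore $\theta(d(A,B^c)/L)\le7k$, and $R(k)\le7L\theta^{-1}(k)$.
\end{proof}

The truncated form of lemma~\ref{lem:keymetric} gives the deviation at each level separately.

\begin{theo}\label{theo:lip}
For every $(\X,d,\mu)$ and every $p\ge10$,
$$
D(p)\asymp\sqrt{\frac p{\lambda_1}}+\sup_{1\le k\le p}\sqrt{\frac pk}\,R(k).
$$
\end{theo}

\begin{proof}
\emph{Upper bound.} Let $L_0\sqrt p$ be larger than the right-hand side, and put $K=1000$ and $\omega=4Kp$. By lemma~\ref{lem:sub}, $R(k)\lesssim L_0\sqrt k$ for $k\le2\omega$. So lemma~\ref{lem:keymetric} applies with $\theta(t)=t^2$ and some $L\lesssim L_0$. Choosing $h$ proportional to $e^{g/K}$, we obtain \eqref{eq:tau} for $U=S_{3L}$.

Let $f$ be $1$-Lipschitz on $\X^n$ with median $m$. Define $s$ by $9L^2s^2=4Kp$ and set $g=\min\{s(f-m)_+,\omega\}$. As $g$ is $s$-Lipschitz, $U_ng-g\le9L^2s^2/4=Kp$. Lemma~\ref{lem:tensor} gives $D(p)\le\omega/s=6L\sqrt{Kp}$.

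\emph{Lower bound.} If $\mu^n(\bA)>e^{-p}$ and $\mu^n(\bB)\ge1/2$, the observable $d(\cdot,\bB)$ shows that $d(\bA,\bB)\le D(p)$. The sets of lemma~\ref{lem:sets} are at distance at least $\sqrt N\,d(A,B^c)$. Hence $\sqrt{p/k}\,R(k)\lesssim D(p)$ for $k\le p/10$, and lemma~\ref{lem:sub} extends this to $k\le p$.

The remaining term is obtained by the central limit argument of \cite{g09,grs15}. Let $f$ be bounded and Lipschitz, with mean $0$ and variance $1$, and let $E>\mu(|\nabla f|^2)$. The functions
$$
e_t(x)=t^{-1}\sup_y\{f(y)-f(x)-d(x,y)^2/(2t)\}
$$
are uniformly bounded, and $\limsup_{t\to0}e_t\le|\nabla f|^2/2$. Fix $s>0$, put $t=s/\sqrt n$, and define
$$
\bA=\Big\{\sum_if(x_i)\ge\sqrt{pn}\Big\},\qquad
\bB=\Big\{\sum_if(x_i)\le\sqrt n,\ \ \sum_ie_t(x_i)\le nE/2\Big\}.
$$
For $p\ge10$, a standard Gaussian variable exceeds $\sqrt p$ with probability larger than $2e^{-p}$. By the central limit theorem and Chebyshev's inequality, these sets have the required measures for large $n$. Summing the definition of $e_t$ over the coordinates gives $\sqrt p-1\le D(p)^2/(2s)+sE/2$. Optimizing in $s$, $E$ and $f$, we get $\sqrt p-1\le D(p)\sqrt{\lambda_1}$ whenever $D(p)$ is finite.
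\end{proof}

\begin{remark}
On the line, the criterion of \cite{g12} combines the Poincar\'e inequality with a bound on the modulus of continuity of the monotone map sending the two-sided exponential law to $\mu$. That modulus also appears in the work of Bobkov and Houdr\'e \cite{bh}. The function $R$ takes its place when there is no order.
\end{remark}

\begin{remark}
Let $1\le\alpha\le2$. By the two theorems, $D(p)=O(p^{1/\alpha})$ is equivalent to \eqref{eq:T} with a cost comparable to $\min\{t^2,t^\alpha\}$. Thus dimension-free concentration for the $\ell^2$ distance always improves to the two-level concentration characterized in \cite{g09}.
\end{remark}

We turn to non-Lipschitz observables. The first step is that the Lyapunov condition implies an estimate of the type introduced by Davies \cite{davies}. The proof combines a forward and a backward martingale, following Lyons and Zheng \cite{lz}.

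\begin{lemme}\label{lem:davies}
If $f\in\L^n(1,b)$, then for $t\ge0$ and $|s|\le1$,
$$
\E\cosh\big(s(f(X_t)-f(X_0))\big)\le e^{s^2bt}.
$$
\end{lemme}

\begin{proof}
Write $\Delta=f(X_t)-f(X_0)$. Let $Z_+$ be the variable inside the expectation in \eqref{eq:super} for $W_+$. Let $Z_-$ be the same variable for $W_-$ and the path reversed at time $t$. Then $\E[Z_+|X_0]\le1$ and $\E[Z_-|X_t]\le1$. The factors $V$ cancel in the product, so \eqref{eq:lyap} gives $\sqrt{Z_+Z_-}\ge e^{\Delta-bt}$. By the Cauchy--Schwarz inequality and reversibility, for $\varphi\ge0$,
\begin{equation}\label{eq:davies}
\E[\varphi(X_0)\varphi(X_t)\cosh\Delta]\le e^{bt}\mu^n(\varphi^2).
\end{equation}
This inequality survives the truncation of $f$. By Fatou's lemma, it is enough to deduce the claim from \eqref{eq:davies} when $f$ is bounded.

Consider the strongly continuous semigroup $K_t\varphi=e^{-sf}P_t(e^{sf}\varphi)$ on $L^2(\mu^n)$. Since $\cosh(s\Delta)\le1-s^2+s^2\cosh\Delta$, we have
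$$
\langle\varphi,K_t\varphi\rangle\le(1-s^2+s^2e^{bt})\|\varphi\|_2^2 .
$$
Differentiating at $t=0$, the quadratic form of its generator is at most $s^2b\|\varphi\|_2^2$. Hence $\|K_t\|\le e^{s^2bt}$, and we evaluate $\langle1,K_t1\rangle$.
\end{proof}

The next lemma replaces lemma~\ref{lem:keymetric}. A different proof is needed, because $\log P_te^g$ does not dominate $g$.

\begin{lemme}\label{lem:keymarkov}
There is a universal constant $C\ge2$ with the following property. Let $M\ge1$, $T>0$ and $1\le\ell\le\infty$. Assume that $\lambda_1T\ge1/M$ and that
\begin{equation}\label{eq:exit}
\P(\tau_B<T\mid X_0\in A)\ge e^{-Mk}
\end{equation}
for all $k$-pairs with $1\le k\le5\ell$. Then \eqref{eq:tau} holds with $Ug=\log P_{2T}e^g$, $K=CM$ and $\omega=K\ell$.
\end{lemme}

\begin{proof}
Let $h\le e^\ell$ be a bounded probability density and put $H=\Ent_\mu(h)$. It is enough to prove that, for every bounded $g$,
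\begin{equation}\label{eq:goal}
\mu(hg)\le\mu(\log P_{2T}e^g)+CMH ,
\end{equation}
and then to take $h$ proportional to $e^{g/K}$. Set
$$
h_0=h1_{\{h\le e\}},\qquad A_j=\{e^j<h\le e^{j+1}\},\qquad m_j=\mu(h1_{A_j}),\qquad j\ge1 .
$$
The function $u\log u-u+1$ is at least $(u-1)^2/(2e)$ on $[0,e]$, and at least $e^{-1}u\log u$ on $[e,\infty)$. Therefore
\begin{equation}\label{eq:levels}
\mu((h_0-1)^2)\le6H,\qquad\sum_jjm_j\le eH .
\end{equation}
Let $\Pi$ be the law of $(X_0,X_T)$. For each $j$ with $\mu(A_j)>0$, so that $j<\ell$, put
$$
\varepsilon_j=\max\{e^{-2j},32\mu(A_j)\},\qquad K_j=2e^{5Mj}.
$$

\emph{Step 1: leaving at a fixed time.} We claim that
\begin{equation}\label{eq:cut}
A\subset A_j,\quad\varepsilon_j\mu(B)<\mu(A)\quad\Longrightarrow\quad K_j\,\Pi(A\times B^c)\ge\mu(A).
\end{equation}
We use Rota's maximal inequality \cite{rota}, namely $\|\sup_tP_t\varphi\|_2\le2\|\varphi\|_2$ for $\varphi\ge0$ and any countable set of times. It follows from Doob's inequality, because $P_{2t}\varphi(X_0)$ is the conditional expectation given $X_0$ of the reverse martingale $\E[\varphi(X_0)\mid X_s,\,s\ge t]$.

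Let $B'$ be the set where $P_{T-t}1_B>1/2$ for some rational $t\in[0,T)$. Then $\mu(B')\le16\mu(B)$, so $(A,B')$ is a $5j$-pair. If $X_t\notin B'$ at such a time $t$, then $X_T\notin B$ with conditional probability at least $1/2$. Using the Markov property along finite sets of times, as in lemma~\ref{lem:sub}, we get
$$
2\,\Pi(A\times B^c)\ge\P(X_0\in A,\ \tau_{B'}<T)\ge e^{-5Mj}\mu(A).
$$

\emph{Step 2: spreading one level.} For a function $\kappa$ on $\X^2$, let $\kappa^{(1)}$ and $\kappa^{(2)}$ be the densities with respect to $\mu$ of the marginals of $\kappa\Pi$. We construct $\kappa_j$ such that
\begin{equation}\label{eq:flow}
0\le\kappa_j\le K_j,\qquad\kappa_j^{(1)}=1_{A_j},\qquad\kappa_j^{(2)}\le\varepsilon_j .
\end{equation}
This is a marriage argument in the manner of Strassen \cite{strassen}. Consider the set of all $(\kappa^{(1)}-\varphi,\kappa^{(2)}+\psi)$ with $0\le\kappa\le K_j$ and $\varphi,\psi\ge0$ in $L^2(\mu)$. It is convex, and it is closed, being the sum of a weakly compact set and a closed convex cone. Suppose that it does not contain $(1_{A_j},\varepsilon_j)$. The Hahn--Banach theorem then gives $u,v\ge0$ in $L^2(\mu)$ with
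$$
K_j\int(u(x)-v(y))_+\,d\Pi<\mu(u1_{A_j})-\varepsilon_j\mu(v).
$$
Write each term as an integral over level sets. For some $s>0$, the sets $A=A_j\cap\{u>s\}$ and $B=\{v>s\}$ satisfy $K_j\Pi(A\times B^c)<\mu(A)-\varepsilon_j\mu(B)$, which contradicts \eqref{eq:cut}. So there is $0\le\kappa\le K_j$ with $\kappa^{(1)}\ge1_{A_j}$ and $\kappa^{(2)}\le\varepsilon_j$. Take $\kappa_j(x,y)=\kappa(x,y)/\kappa^{(1)}(x)$ for $x\in A_j$, and zero elsewhere.

\emph{Step 3: reduction to a square integrable density.} Define
$$
\pi(x,y)=h_0(x)+\sum_jh(x)\kappa_j(x,y).
$$
Then $\pi^{(1)}=h$. Moreover $h':=\pi^{(2)}=P_Th_0+w$, where
$$
0\le w\le\sum_je^{j+1}\varepsilon_j\le90,\qquad\mu(w)=\sum_jm_j .
$$
The terms of $\pi$ have disjoint supports in $x$. Hence \eqref{eq:levels} and \eqref{eq:flow} give
$$
\chi^2:=\mu((h'-1)^2)\lesssim H,\qquad \Ent_\Pi(\pi)\le H+\sum_jm_j\log K_j\lesssim MH .
$$
Put $G=\log P_Te^g$. By reversibility $\int e^{g(x)-G(y)}d\Pi=1$, so \eqref{eq:gibbs} applied to $\Pi$ yields
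\begin{equation}\label{eq:first}
\mu(hg)-\mu(h'G)\le\Ent_\Pi(\pi)\lesssim MH .
\end{equation}

\emph{Step 4: the spectral gap.} This step is a semigroup analogue of the transportation-variance inequality, for which see \cite{liu}. Let $G_t=\log P_te^G$ and $I=\mu(h'G)-\Ent_\mu(h')$. Relative entropy decreases under a Markov kernel. Applying this to $h'\mu$ and $e^G\mu$, we get
$$
I\le\mu(G_t\,P_th')-\Ent_\mu(P_th')\le\mu(G_t)+\chi\sqrt{\Var_\mu(G_t)} .
$$
On the other hand, \eqref{eq:form} and $2\cosh u-2\ge u^2$ give, for $t>0$,
$$
\frac d{dt}\mu(G_t)=-\cE_\mu(e^{G_t},e^{-G_t})\ge\cE_\mu(G_t,G_t)\ge\lambda_1\Var_\mu(G_t).
$$
Thus $\delta(t)=I-\mu(G_t)$ is non-increasing, and $\chi^2\delta'\le-\lambda_1\delta^2$ as long as $\delta>0$. It follows that $\delta(T)\le\chi^2/(\lambda_1T)\le M\chi^2$. Since $\Ent_\mu(h')\le\chi^2$,
$$
\mu(h'G)-\mu(\log P_{2T}e^g)\le(1+M)\chi^2\lesssim MH .
$$
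Together with \eqref{eq:first}, this proves \eqref{eq:goal}.
\end{proof}

We can now determine the deviation of the Lyapunov class, up to the exponential term $\sqrt a\,p$ which is already present in the bound of \cite{gj}.

\begin{theo}\label{theo:lyap}
For every reversible Markov process, all $a,b>0$ and all $p\ge10$,
$$
\sqrt a\,p+D(p;a,b)\ \asymp\ \sqrt a\,p+\sqrt{\frac{bp}{\lambda_1}}+\sqrt a\,\sup_{1\le k\le p}\frac pk\,R_{bk/(ap)}(k).
$$
\end{theo}

\begin{proof}
By scaling we assume $a=1$. Write $\beta=b/p$ and $D=D(p;1,b)$.

\emph{Upper bound.} Let $M_0p$ be the right-hand side, assumed finite. By lemma~\ref{lem:sub}, $R_{\beta k}(k)\le20M_0k$ for $1\le k\le20p$. Put $M=40M_0$ and $T=M/\beta$. For a $k$-pair in this range,
$$
\P(\tau_B<T\mid X_0\in A)\ge e^{-R_{\beta k}(k)}-e^{-\beta kT}\ge e^{-Mk/2}-e^{-Mk}\ge e^{-Mk}.
$$
Also $\beta/\lambda_1\le M_0^2$, so $\lambda_1T\ge1/M$. Lemma~\ref{lem:keymarkov} with $\ell=4p$ gives \eqref{eq:tau} with $K=CM$ and $\omega=4Kp$.

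Let $f\in\L^n(1,b)$ have median $m$, and put $g=(f-m)_+\wedge\omega$. By Jensen's inequality, reversibility and lemma~\ref{lem:davies},
$$
\mu^n(\log P_{2T}e^g-g)\le\log\E\cosh\big(g(X_{2T})-g(X_0)\big)\le2bT=2Mp\le Kp .
$$
Lemma~\ref{lem:tensor} yields $D\le4Kp\lesssim M_0p$.

\emph{Lower bound.} Assume $D<\infty$. We first show that if $\mu^n(\bA)\ge2e^{-p}$ and $\mu^n(\bB)\ge1/2$, then
\begin{equation}\label{eq:resolvent}
\int_0^\infty be^{-bt}\,\P(X_t\in\bB\mid X_0\in\bA)\,dt\ge\tfrac18e^{-4D}.
\end{equation}
The observable comes from Agmon's supersolution construction \cite{agmon}. For $\eta>0$ let
$$
u=\eta+\int_0^\infty be^{-bt}P_t1_{\bB}\,dt,\qquad f=\tfrac12\log u,\qquad V=\sqrt u .
$$
Then $W_+=u$, $W_-=1$ and $\L u=b(u-\eta-1_{\bB})\le bu$. Hence $\pm f\in\L^n(1,b)$. The function $u-\eta$ takes values in $[0,1]$ and has mean at least $1/2$, so $\mu^n(u\ge1/4)\ge1/3>e^{-p}$. Every median of $f$ is therefore at least $-\log2-D$. Applying \eqref{eq:dev} to $-f$, we see that $u\ge e^{-4D}/4$ outside a set of measure at most $e^{-p}\le\mu^n(\bA)/2$. Averaging over $\bA$ and letting $\eta\to0$ gives \eqref{eq:resolvent}.

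Take first the sets of lemma~\ref{lem:sets}, and put $q=\E[e^{-\beta k\tau_B}\mid X_0\in A]$. Then $\P(X_t\notin B\mid X_0\in A)\le e^{\beta kt}q$, for rational $t$ by Markov's inequality and for all $t$ by continuity. Condition on the set of coordinates which start in $A$. To reach $\bB$, at least $N$ of the first $2N$ such coordinates must be outside $B$ at time $t$. By independence,
$$
\P(X_t\in\bB\mid X_0\in\bA)\le(4e^{\beta kt}q)^N\le e^{bt/10}(4q)^N .
$$
So \eqref{eq:resolvent} gives $N\log(1/q)\lesssim p+D$. This bounds $(p/k)R_{\beta k}(k)$ for $k\le p/10$, and lemma~\ref{lem:sub} covers the other values of $k$.

Next let $\varphi$ be a function in the domain of $\cE_\mu$ with mean $0$ and variance $1$, and let $E>\cE_\mu(\varphi,\varphi)$. By the spectral theorem and Jensen's inequality, $c_t:=\mu(\varphi P_t\varphi)\ge e^{-tE}$. Put $F=n^{-1/2}\sum_i\varphi(x_i)$, $\bA=\{F\ge\sqrt p\}$ and $\bB=\{F\le m\}$, where $m$ is a median of $F$. These sets are admissible in \eqref{eq:resolvent} for large $n$. The pair $(F(X_0),F(X_t))$ converges in law to a pair of standard Gaussian variables with correlation $c_t$. Using $1/(e^x-1)\ge1/x-1/2$, we get
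$$
\limsup_{n\to\infty}\P(X_t\in\bB\mid X_0\in\bA)\le\exp\Big(-\frac p{2(e^{2tE}-1)}\Big)\le\exp\Big(\frac p4-\frac p{4tE}\Big).
$$
Since $bt/2+p/(4tE)\ge\sqrt{bp/(2E)}$, Fatou's lemma and \eqref{eq:resolvent} give
$$
\sqrt{bp/(2E)}\le4D+p/4+\log16 .
$$
Letting $E$ decrease to $\lambda_1$ completes the proof.
\end{proof}

Our last main result identifies the exact content of Gaussian-exponential concentration.

\begin{theo}\label{theo:converse}
For a reversible Markov process, the following are equivalent.

$(i)$ There is $c>0$ such that, for all $n$, $a$, $b$ and $f\in\L^n(a,b)$, the function $f$ is integrable and
$$
\mu^n\big(f-\mu^n(f)>r\big)\le\exp\Big(-c\min\Big\{\frac{r^2}b,\frac r{\sqrt a}\Big\}\Big),\qquad r\ge0 .
$$

$(ii)$ We have $\lambda_1>0$ and $\sup_{k\ge1}R_k(k)/k<\infty$.

$(iii)$ We have $\lambda_1>0$, and there are $T$ and $M$ such that \eqref{eq:exit} holds for all $k\ge1$ and all $k$-pairs.

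$(iv)$ The semigroup is reverse hypercontractive at some time: there are $t>0$ and $\gamma\in(0,1)$ such that
$$
\exp\mu(\log P_t\varphi)\ge\mu(\varphi^\gamma)^{1/\gamma}
$$
for all $\varphi$ bounded away from $0$ and $\infty$.
\end{theo}

\begin{proof}
Assume $(i)$. Applying it to $f$ and $-f$ gives $D(p;1,p)=O(p)$, and $(ii)$ follows from theorem~\ref{theo:lyap}. The bound $\P(\tau_B<T\mid X_0\in A)\ge e^{-R_k(k)}-e^{-kT}$ shows that $(ii)$ implies $(iii)$. After increasing $M$, lemma~\ref{lem:keymarkov} with $\ell=\infty$ shows that $(iii)$ implies $(iv)$.

Finally, $(iv)$ is \eqref{eq:tau} with $K=1/\gamma$ and $\omega=\infty$, so it tensorizes. Let $g$ be a truncation of $f\in\L^n(1,b)$. For $|s|\le1$, Jensen's inequality and lemma~\ref{lem:davies} give
$$
\gamma^{-1}\log\mu^n\big(e^{\gamma s(g-\mu^n(g))}\big)\le\mu^n(\log P_te^{sg}-sg)\le s^2bt .
$$
This bounds the variances of the truncations uniformly, so $f$ is integrable and the estimate passes to $f$. After scaling, every $f\in\L^n(a,b)$ satisfies
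$$
\log\mu^n\big(e^{s(f-\mu^n(f))}\big)\le\frac{bts^2}\gamma,\qquad|s|\le\frac\gamma{\sqrt a}.
$$
Chebyshev's inequality gives $(i)$.
\end{proof}

\begin{remark}
Mossel, Oleszkiewicz and Sen \cite{mos} showed that the entropic inequality gives $(iv)$ at every time, with $\gamma=1-e^{-\rho t}$. Taking $t=1/\rho$ recovers, for the class $\L^n(a,b)$ and up to constants, the estimate of \cite{gj}. For diffusions, Conforti and Ripani \cite{cr} related reverse hypercontractivity to an entropic transportation inequality, of which \eqref{eq:goal} is a dual form, and to a concentration property expressed through the semigroup. What is added here is the link with Lyapunov observables, and the criteria $(ii)$ and $(iii)$ on a single copy of the process.
\end{remark}

\section{Examples}\label{sect:ex}

\subsection{Perturbations of Talagrand's inequality}
The function $R$ is insensitive to small scales. Apart from the spectral gap, $T_2$ is therefore a property of the coarse geometry of the measure.

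\begin{coro}\label{cor:stab}
Let $\mu,\sigma,\nu$ be probability measures on $\X$. Assume that $e^{-\kappa}\le d\sigma/d\mu\le e^\kappa$, and that some coupling of $\sigma$ and $\nu$ is carried by $\{d\le\delta\}$. Then
$$
C_2(\nu)\lesssim\frac1{\lambda_1(\nu)}+(1+\kappa)\,C_2(\mu)+\delta^2 .
$$
\end{coro}

\begin{proof}
Here $R$ refers to $\mu$. Let $(A,B)$ be a $k$-pair for $\nu$, and let $A'$ and $F$ be the closed $\delta$-neighbourhoods of $A$ and $B^c$. Then
$$
\mu(A')\ge e^{-\kappa}\nu(A),\qquad\mu(F^c)\le e^\kappa\nu(B),\qquad\mu(F)\ge e^{-\kappa}/2 .
$$
Take $r>R(1+\kappa)$ and put $B'=\{d(\cdot,F)>r\}$. If $\mu(B')>1/2$, then $F$ and the complement of $B'$ form a $(1+\kappa)$-pair for $\mu$, which contradicts the choice of $r$. Hence $(A',B')$ is a $(k+2\kappa)$-pair for $\mu$, and
$$
d(A,B^c)\le2\delta+r+R(k+2\kappa).
$$
Apply theorem~\ref{theo:transport} to both measures.
\end{proof}

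For $\delta=0$ we have $\lambda_1(\nu)\ge e^{-2\kappa}\lambda_1(\mu)$, and we recover the stability of $T_2$ under bounded perturbations proved in \cite{grs11}. For $\kappa=0$, the corollary applies in any dimension to the convolution of $\mu$ with a law carried by the ball of radius $\delta$.

Lipschitz perturbations of the potential behave differently: even a linear one can destroy $T_2$. Let $\phi:[0,\infty)\to[0,\infty)$ be the tent function of height $j$ on each interval $[4j^2,4j^2+2j]$, $j\ge1$, and zero elsewhere. It is $1$-Lipschitz and $\phi(s)\le\sqrt s$. In the Euclidean plane, let $\mu$ be the standard Gaussian law on the horizontal axis, which satisfies $T_2$ by \cite{tal}. Let $\mu'$ be the image of $e^{-s}ds$ under the curve
$$
s\longmapsto(\phi(s),1-e^{-s}),\qquad s\ge0 .
$$
Put $\nu=(\mu+\mu')/2$, and let $\X$ be its support.

The measure $\nu$ satisfies $T_2$. Indeed, the Gaussian and exponential laws both satisfy a Hardy inequality $\int(f-f(0))^2\lesssim\int(f')^2$. The curve is Lipschitz and starts at the origin, so $\lambda_1(\nu)>0$. Next, the part of the curve above $[j,j+1)$ has $\mu'$-mass at most $e^{-j^2}\lesssim\mu([j,j+1)\times\{0\})$. Redistribute it on that segment proportionally to $\mu$. This moves points by at most $2$, and turns $\nu$ into a measure whose density with respect to $\mu$ is bounded above and below. Corollary~\ref{cor:stab} applies.

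Now let $\tilde\nu$ be the probability measure proportional to $e^{2x_1}\nu(dx)$. In the parameter $s$, its density is proportional to $e^s$ on $[4j^2,4j^2+j]$. Let $f_j$ be zero on the axis and equal to $(s-4j^2)_+\wedge1$ on the curve. It extends to a Lipschitz function on $\X$, whose slope is at most $1$ and vanishes outside the arc $4j^2\le s\le4j^2+1$. Thus $\tilde\nu(|\nabla f_j|^2)\lesssim e^{-j}\Var_{\tilde\nu}(f_j)$ for $j\ge2$. So $\tilde\nu$ has no spectral gap, and by theorem~\ref{theo:lip} its dimension-free deviation is infinite.

\subsection{Birth-death processes}
Let $\mu(\{x\})=2\cdot3^{-x-1}$ on $\N$. Consider the process which jumps from $x\ge1$ to $x-1$ at rate $r_x>0$, and from $x-1$ to $x$ at rate $r_x/3$. We assume that the rates grow at most polynomially, so that the process does not explode. It is reversible for $\mu$, and the Hardy criterion of Miclo \cite{miclo} gives
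$$
\frac1{\lambda_1}\asymp\sup_{x\ge1}\ 3^{-x}\sum_{i=1}^x\frac{3^i}{r_i}\asymp\sup_{x\ge1}\frac1{r_x}.
$$

The time needed to go from $x$ to $x-1$ has mean $3/(2r_x)$. Let $q_x$ be its Laplace transform at $\beta$. Then $r_x(1-q_x)\le3\beta/2$, and conditioning on the first jump gives
$$
1+\frac\beta{r_x}\ \le\ \frac1{q_x}=1+\frac{\beta+r_{x+1}(1-q_{x+1})/3}{r_x}\ \le\ 1+\frac{3\beta}{2r_x}.
$$
For an integer $k\ge1$ put
$$
\Sigma_\beta(k)=\sup_{x\ge0}\sum_{i=x+1}^{x+k}\log(1+\beta/r_i).
$$
The sets $\{x+k\}$ and $[x+1,\infty)$ form a $2k$-pair, so $\Sigma_\beta(k)\le2R_\beta(k)$ by lemma~\ref{lem:sub}. Conversely, let $(A,B)$ be a $k$-pair and $x=\min A$. The point $x$ carries at least two thirds of the mass of $A$, and the point $(x-k-1)_+$ is too heavy to belong to $B$. Hence
$$
\tfrac12\Sigma_\beta(k)\le R_\beta(k)\le1+3\Sigma_\beta(k).
$$
Theorem~\ref{theo:lyap} is now explicit in the rates, and theorem~\ref{theo:converse} gives the criterion \eqref{eq:bd}. For the $M/M/1$ queue, where $r_x=1$, we find
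$$
\sqrt a\,p+D(p;a,b)\asymp\sqrt{bp}+\sqrt a\,p\,\log(2+b/a).
$$

Finally, take $r_x=x$, except that $r_x=1$ when $x$ is a power of $2$. A window of length $k$ contains at most $1+\log_2k$ such powers, and $\prod_{i\le k}(1+k/i)\le4^k$. So \eqref{eq:bd} holds. On the other hand, for $N$ a large power of $2$, let $h$ be the probability density proportional to $1$ on $[N,\infty)$ and to $N^{-1}9^{x-N+1}$ at $x<N$. Then $\Ent_\mu(h)\asymp N$. In $\cE_\mu(h,\log h)$, the edge $\{N-1,N\}$ contributes $O(\log N)$ and the other edges contribute $O(1)$ in total. The entropic inequality therefore fails, although the process has dimension-free Gaussian-exponential concentration.

\begin{thebibliography}{99}

\bibitem{agmon} S. Agmon. \emph{Lectures on exponential decay of solutions of second-order elliptic equations}. Princeton University Press, 1982.

\bibitem{br} F. Barthe and C. Roberto. Sobolev inequalities for probability measures on the real line. \emph{Studia Math.} 159, 2003.

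\bibitem{bmm} W. Bednorz, R. Martynek and R. Meller. A Gaussian chain-rule proof of the Banach-space Hanson--Wright bound. arXiv:2609.23147, 2026.

\bibitem{bgl} S. Bobkov, I. Gentil and M. Ledoux. Hypercontractivity of Hamilton--Jacobi equations. \emph{J. Math. Pures Appl.} 80, 2001.

\bibitem{bh} S. Bobkov and C. Houdr\'e. Weak dimension-free concentration of measure. \emph{Bernoulli} 6, 2000.

\bibitem{bl} S. Bobkov and M. Ledoux. Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution. \emph{Probab. Theory Related Fields} 107, 1997.

\bibitem{cg} P. Cattiaux and A. Guillin. On quadratic transportation cost inequalities. \emph{J. Math. Pures Appl.} 86, 2006.

\bibitem{cgw} P. Cattiaux, A. Guillin and L. Wu. A note on Talagrand's transportation inequality and logarithmic Sobolev inequality. \emph{Probab. Theory Related Fields} 148, 2010.

\bibitem{cr} G. Conforti and L. Ripani. Around the entropic Talagrand inequality. \emph{Bernoulli} 26, 2020.

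\bibitem{davies} E. B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109, 1987.

\bibitem{g09} N. Gozlan. A characterization of dimension free concentration in terms of transportation inequalities. \emph{Ann. Probab.} 37, 2009.

\bibitem{g12} N. Gozlan. Transport-entropy inequalities on the line. \emph{Electron. J. Probab.} 17, 2012.

\bibitem{grs11} N. Gozlan, C. Roberto and P.-M. Samson. A new characterization of Talagrand's transport-entropy inequalities and applications. \emph{Ann. Probab.} 39, 2011.

\bibitem{grs15} N. Gozlan, C. Roberto and P.-M. Samson. From dimension free concentration to the Poincar\'e inequality. \emph{Calc. Var. Partial Differential Equations} 52, 2015.

\bibitem{gj} A. Guillin and A. Joulin. Measure concentration through non-Lipschitz observables and functional inequalities. \emph{Electron. J. Probab.} 18, 2013.

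\bibitem{liu} Y. Liu. The Poincar\'e inequality and quadratic transportation-variance inequalities. \emph{Electron. J. Probab.} 25, 2020.

\bibitem{lz} T. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem{maurey} B. Maurey. Some deviation inequalities. \emph{Geom. Funct. Anal.} 1, 1991.

\bibitem{mazya} V. Maz'ya. \emph{Sobolev spaces}. Springer, 1985.

\bibitem{meller} R. Meller. Moment estimates for chaoses with regular moment growth. arXiv:2610.05829, 2026.

\bibitem{miclo} L. Miclo. An example of application of discrete Hardy's inequalities. \emph{Markov Process. Related Fields} 5, 1999.

\bibitem{mos} E. Mossel, K. Oleszkiewicz and A. Sen. On reverse hypercontractivity. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{ov} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

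\bibitem{rota} G.-C. Rota. An ``Alternierende Verfahren'' for general positive operators. \emph{Bull. Amer. Math. Soc.} 68, 1962.

\bibitem{strassen} V. Strassen. The existence of probability measures with given marginals. \emph{Ann. Math. Statist.} 36, 1965.

\bibitem{tal} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.

\end{thebibliography}

\end{document}
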